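\documentclass[a4paper,10pt]{amsart}
\usepackage[top=0.8in,bottom=0.8in,left=1.25in,right=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\oO}{\mathcal{O}}
\newcommand{\yY}{\mathcal{Y}}
\newcommand{\dD}{\mathcal{D}}
\newcommand{\gG}{\mathcal{G}}
\newcommand{\jJ}{\mathcal{J}}
\newcommand{\kK}{\mathcal{K}}
\newcommand{\lL}{\mathcal{L}}
\newcommand{\nN}{\mathcal{N}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\dR}{\mathbf{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\DT}{\mathrm{DT}}
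\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{\mathbf{R}Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Cok}{Cok}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\hgt}{ht}

\title{Genus zero Gopakumar-Vafa type invariants without stable pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cao, Maulik and Toda conjectured that the genus zero GV type invariants of a Calabi-Yau 4-fold are $\DT_4$ invariants of one-dimensional stable sheaves. They proved this for primitive classes on the product of a complete intersection CY 3-fold and an elliptic curve, using the GW/PT correspondence and wall-crossing. We give a direct algebraic proof which uses neither, and which applies to every curve class on every projective CY 3-fold. Their theorem on local surfaces follows from the same argument. Their computer verification for local curves is replaced by one use of the residue theorem.
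\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $Y$ be a Calabi-Yau 3-fold and $\beta\in H_2(Y,\mathbb{Z})$ a non-zero class. Rational curves of class $\beta$ can be counted as stable maps, which gives the Gromov-Witten invariant $\GW_{0,\beta}(Y)\in\mathbb{Q}$. Katz \cite{Katz} proposed to count one-dimensional stable sheaves $F$ with $[F]=\beta$ and $\chi(F)=1$ instead. He conjectured that the resulting Donaldson-Thomas invariants satisfy
\begin{equation}\label{katz}
\GW_{0,\beta}(Y)=\sum_{k|\beta}\frac{1}{k^3}\DT_3(\beta/k).
\end{equation}

\subsection{GV type invariants on CY 4-folds}
On a projective CY 4-fold $X$ the corresponding invariants take an insertion $\gamma\in H^4(X,\mathbb{Z})$. The following conjecture says that the GV type invariants of Klemm-Pandharipande \cite{KP} again count stable sheaves.

\begin{conj}\emph{(\cite{CMT})}\label{conj}
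There is a choice of orientations for which
\[
\GW_{0,\beta}(\gamma)=\sum_{k|\beta}\frac{1}{k^2}\DT_4(\beta/k\mid\gamma).
\]
\end{conj}

The introduction of \cite{CMT} states three theorems in support of it: one for compact 4-folds, which we regard as the main one, one for local surfaces and one for local curves. We prove all three, under weaker hypotheses. The conjecture for a general 4-fold is not addressed.

\subsection{Main result: compact examples}
\begin{thm}\emph{(Theorem \ref{thm:product})}\label{intro:product}
Let $X=Y\times E$, where $Y$ is a projective CY 3-fold and $E$ is an elliptic curve. Conjecture \ref{conj} holds for every non-zero $\beta\in H_2(Y)\subseteq H_2(X)$ and $\gamma=H\cdot Y$, where $H$ is any divisor on $X$. In particular, for primitive $\beta$ we have
\[
\GW_{0,\beta}(H\cdot Y)=\DT_4(\beta\mid H\cdot Y).
\]
\end{thm}

The theorem of \cite{CMT} is the case in which $\beta$ is primitive and $Y$ is a complete intersection in a product of projective spaces. As observed there, the whole difficulty lies in the following statement about $Y$.

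\begin{thm}\emph{(Theorem \ref{thm:katz})}\label{intro:katz}
The identity (\ref{katz}) holds on every quasi-projective CY 3-fold for which the moduli spaces defining its terms are proper.
\end{thm}

\subsection{Local surfaces and local curves}
\begin{thm}\emph{(Theorem \ref{thm:surface})}
Let $X=\Tot_S(\oO_S\oplus K_S)$, where $S$ is a smooth projective surface with $-K_S$ nef. If $-K_S\cdot\beta>0$, then $M_{X,\beta}^{\mathbb{C}^*}=M_{S,\beta}$, and for suitable orientations
\[
\GW^{\rm res}_{0,\beta}=\sum_{k|\beta}\frac1{k^3}\DT_4^{\rm res}(\beta/k).
\]
\end{thm}

This contains both cases treated in \cite{CMT}: toric del Pezzo surfaces, and the class of a section plus $n$ fibers on a rational elliptic surface.

\begin{thm}\emph{(Theorem \ref{thm:curve})}
For every CY 4-fold $\Tot_C(L_1\oplus L_2\oplus L_3)$ over a smooth projective curve $C$, the equivariant invariants satisfy
\[
\GW_{0,2[C]}=\DT_4(2[C])+\tfrac18\DT_4([C]).
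\]
\end{thm}

In \cite{CMT} this is proved for $g(C)\geqslant1$, and checked by computer for $C=\PP^1$ with $|\deg L_1|,|\deg L_2|\leqslant10$.

\subsection{The method and earlier work}
The proof of (\ref{katz}) in \cite{CMT} passes through stable pairs. It combines the all genus GW/PT correspondence of Pandharipande-Pixton \cite{PP} with Toda's wall-crossing formula \cite{Toda1}, which rests on Joyce-Song theory \cite{JS}. Pardon \cite{Pardon} has since proved the correspondence for all CY 3-folds, by reducing it to the theory of local curves \cite{BP,OP}. With GV finiteness \cite{DIW} and the same wall-crossing, this gives (\ref{katz}) for all projective $Y$, by the argument of \cite[Appendix A]{CMT}. So what is new in Theorem \ref{intro:product} is its proof. On 4-folds, Karpov-Thimm \cite{KT} use Pardon's method for the stable pair analogue of Conjecture \ref{conj}, and Cao \cite{Cao} proves the conjecture for $\oO_{\PP^2}(-1)\oplus\oO_{\PP^2}(-2)$ by localization.

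We compare stable maps with stable sheaves directly. Intersecting a curve with a hyperplane maps both moduli spaces to a projective space $P$. After pulling back to an affine bundle $B\to P$ with $B$ affine, all the curves lie in one family over $B$. The formal neighborhood of this family has no $H^2$, so it deforms freely. A dimension count shows that after a general deformation only smooth curves contribute. Those of positive genus contribute zero, and the rational ones give the factor $1/k^3$. Stable pairs, wall-crossing, degeneration formulas and higher genus GW invariants do not appear. The only enumerative input is the Aspinwall-Morrison formula.

The idea of deforming a neighborhood of each curve, in a way that depends on the curve, and then counting dimensions is Pardon's (his `graph trick' and generic transversality), following Ionel-Parker \cite{IP}. We use no result of those papers. The affine bundle $B$ lets one formal deformation replace Pardon's Grothendieck group of 1-cycles and his patching of analytic deformations. The use of torsion line bundles in positive genus comes from \cite{Beauville,Toda2}, and the sheaves on a $(-1,-1)$-curve are treated in \cite{Katz}. The reductions from 4-folds to 3-folds and the integrand for local curves are from \cite{CMT}; we include their proofs.

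\subsection{Notation and convention}
We work over $\mathbb{C}$, and Chow groups have rational coefficients. A CY variety is a smooth variety with trivial canonical bundle. A sum over $k|\beta$ runs over the pairs $(k,\beta')$ with $\beta'$ effective and $k\beta'=\beta$. The projection of a family to its base is denoted by $\pi$, and $\{\,\cdot\,\}_n$ is the $n$-dimensional part of a cycle class.

\section{Definitions and standard facts}

\subsection{The invariants}
Let $M_{Y,\beta}$ be the moduli space of compactly supported one-dimensional stable sheaves $F$ on a variety $Y$, with $[F]=\beta$ and $\chi(F)=1$. Stability means that every non-zero proper subsheaf has $\chi\leqslant0$. Hence every non-zero quotient has $\chi\geqslant1$. The moduli space is fine. For a CY 3-fold $Y$ we set, using the virtual classes of \cite{BF,Thomas},
\[
\GW_{0,\beta}(Y)=\deg[\Mb_{0,0}(Y,\beta)]^{\vir},\qquad \DT_3(\beta)=\deg[M_{Y,\beta}]^{\vir}.
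\]
The two virtual tangent bundles have rank zero, and their $K$-theory classes are
\begin{equation}\label{TT}
\TT=\dR\pi_*f^*T_Y-\RHom_\pi(\Omega_\pi,\oO),\qquad \TT=-\RHom_\pi(F,F).
\end{equation}
In the second formula the trivial line bundles $\Hom$ and $\Ext^3$ cancel.

For a CY 4-fold $X$ we set $\GW_{0,\beta}(\gamma)=\int_{[\Mb_{0,1}(X,\beta)]^{\vir}}\mathrm{ev}^*\gamma$ and
\[
\DT_4(\beta\mid\gamma)=\int_{[M_{X,\beta}]^{\vir}}\tau(\gamma),\qquad \tau(\gamma)=\pi_*(\gamma\cup\mathrm{ch}_3(F)).
\]
The virtual class is that of \cite{CL,BJ}. We use its algebraic construction \cite{OT1}, which gives the same invariants \cite{OT2}.

\subsection{Review of standard facts}
Besides the intersection theory of \cite{Fulton}, which is valid over a regular base \cite[\S20.1]{Fulton}, we use the following.

\begin{enumerate}
\item[(F1)] For $M$ embedded in a smooth $A$ over a field, Fulton's class $c_F(M)=c(T_A)\cap s(M,A)$ does not depend on $A$ \cite[Example 4.2.6]{Fulton}. The same exact sequence of cones gives $c_F(M')=c(T_g)\cap g^*c_F(M)$ for smooth $g\colon M'\to M$. The virtual class of a perfect obstruction theory of virtual dimension zero is $\{c(-\TT)\cap c_F(M)\}_0$. This also holds for stacks of genus zero stable maps \cite{Siebert}.

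\item[(F2)] Every projective variety carries an affine bundle (a torsor under a vector bundle) whose total space is affine \cite{Jou}. Pull-back along an affine bundle is injective on Chow groups.

\item[(F3)] Let $\Lambda$ be a noetherian ring, complete for an ideal $\mathfrak a$, and let $Z_n$ be proper $\Lambda/\mathfrak a^{n+1}$-schemes, compatible under base change. Then $\Lambda'=\varprojlim H^0(\oO_{Z_n})$ is finite over $\Lambda$, and the kernel of $\Lambda'\to H^0(\oO_{Z_n})$ lies in $\mathfrak a\Lambda'$ for $n\gg0$. If the $Z_n$ carry compatible ample line bundles, they come from a projective $\Lambda$-scheme, and compatible coherent sheaves and morphisms algebraize uniquely \cite[3.4.2--3.4.4, 5.1.4, 5.4.1, 5.4.5]{EGA}.

\item[(F4)] Let $U_0$ be closed in a noetherian affine scheme $U$. A vector bundle on $U_0$ lifts to an affine \'etale neighborhood of $U_0$. If a bounded complex of vector bundles on $U_0$ represents the restriction of a perfect complex on $U$, it lifts on such a neighborhood to a representative of that complex \cite[More on Algebra, Sections `Lifting' and `Lifting complexes']{Stacks}.

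\item[(F5)] The smooth stack $\Mb_{0,0}(\PP^n,d)$ has a finite flat cover by a smooth projective variety \cite{KV}.

\item[(F6)] We have $\int_{\Mb_{0,0}(\PP^1,m)}e\big(R^1\pi_*f^*\oO(-1)^{\oplus2}\big)=1/m^3$ \cite{AM,Manin}.
\end{enumerate}

\section{Genus zero GV/DT formula for CY 3-folds}

In this section $Y$ is a quasi-projective CY 3-fold. The letter $\sM$ stands for any one of the finitely many spaces $\Mb_{0,0}(Y,\beta)$ and $M_{Y,\beta/k}$, all of which are assumed proper.

To treat them together, we attach to a stable map $f$ the sheaf $F=f_*\oO$ and the integer $k=1$. In genus zero $R^1f_*\oO=0$, so a family of stable maps gives a flat family of pure one-dimensional sheaves, compatibly with base change. In all cases we call $k[F]$ the \emph{cycle} of the point of $\sM$. It has class $\beta$.

\subsection{An affine parameter space}
Containing a given curve imposes at least $a+1$ conditions on forms of degree $a$. Taking $a>\dim\sM$ for all $\sM$, we find an embedding $Y\subset\PP^n$ and a smooth hyperplane section $D$ which contains no component of any of our cycles. Put $d=D\cdot\beta$. Let $P$ be the projective space of forms of degree $d$ on $H^0(\PP^n,\oO(1))$, and put $N=\dim P$.

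For a family over $T$, purity shows that $F|_D$ is finite and flat over $T$. So the form
\begin{equation}\label{rho}
\ell\longmapsto\det\big(\ell\colon\pi_*(F|_D)\to\pi_*(F|_D(1))\big)^k
\end{equation}
defines a morphism $\rho\colon T\to P$. If a cycle meets $D$ in $\sum m_ix_i$, its form is $\prod\ell(x_i)^{m_i}$.

Choose an affine bundle $p\colon B\to P$ with $B$ affine. Let $\Gamma\subset Y\times B$ be the union of the supports of the objects parametrized by the spaces $\sM\times_PB$, and let $I$ be its radical ideal. Then $\Gamma$ is projective over $B$. A fiber $\Gamma_b$ meets $D$ only in the finitely many points determined by $p(b)$, so $\dim\Gamma_b\leqslant1$.

\subsection{Deforming the 3-fold}
By a \emph{smooth formal 3-fold} over a noetherian ring $R$ we mean a noetherian formal scheme $\yY$ which is locally cut out, in the completion of $\mathbb{A}^{c+3}_R$ along a closed subset, by $c$ equations with Jacobian of rank $c$. It is flat over $R$ with regular fibers, has the infinitesimal lifting property, and has a relative tangent bundle $T_\yY$ of rank three. Sheaves on $\yY$ in our moduli problems are always killed by an ideal of definition.

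Suppose that a divisor $\dD\subset\yY$ is identified with a completion of $D\times\Spec R$. Then (\ref{rho}) makes sense on $\yY$. A derivation $\partial$ of $R$ acts on $\oO_\dD$. Locally it extends to a derivation of $\oO_\yY$ inducing this action, uniquely up to a section of $T_\yY(-\dD)$. The differences of the local extensions give a Kodaira-Spencer class $\kappa(\partial)\in H^1(T_\yY(-\dD))$.

\begin{prop}\label{prop:family}
For some $r$, there is a smooth formal 3-fold $\yY$ over the regular ring
\[
R=\oO(B)[[\eps_1,\ldots,\eps_r]],
\]
with a divisor $\dD$ and an ideal of definition $\kK$, such that the following hold.
\begin{enumerate}
\item Each $\Sigma_j=V(\kK^j)$ is projective over $R$, with fibers of dimension at most one, and $\oO(\dD)$ is ample on it. The divisor $\dD$ is the completion of $D\times\Spec R$ along a subscheme finite over $R$. Modulo $\eps$, the pair $(\yY,\dD)$ is the completion of $(Y\times B,D\times B)$ along $\Gamma$.
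\item The classes $\kappa(\partial/\partial\eps_i)$ generate the $\oO(B)$-module $H^1(V(I^{2d}),T_Y(-D))$.
\item For each $\sM$, the objects of the same type and class in the fibers of $\yY$ which satisfy $\rho=p$ form a stack $M$ proper over $R$, with $M\times_RB=\sM\times_PB$. Its universal object lies scheme-theoretically on $\Sigma_1$.
\end{enumerate}
\end{prop}

In (3), the class of a curve in a fiber of $\yY$ is the class in $H_2(Y,\mathbb{Z})$ of a specialization to $\eps=0$. It is well defined and locally constant in families, because a connected proper $R$-scheme remains connected modulo $\eps$.

\begin{proof}
\emph{Step 1: deformation.} Let $\widehat Y$ be the completion of $Y\times B$ along $\Gamma$. Each $V(I^j)$ is proper over the affine variety $B$ with fibers of dimension at most one. So for coherent sheaves on it, $H^2$ vanishes and $H^1$ is right exact. By the Mittag-Leffler condition the same is true on $\widehat Y$. We may therefore choose $v_1,\ldots,v_r\in H^1(\widehat Y,T_Y(-D))$ whose images generate the finite module in (2).

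Represent the $v_i$ by cocycles on an affine cover. Glue the trivial deformations of the members of the cover by automorphisms $\exp(\sum\eps_iv_i+\cdots)$, all of whose coefficients are sections of $T_Y(-D)$. The higher terms can be chosen order by order to satisfy the cocycle condition, since the obstructions lie in $H^2(\widehat Y,T_Y(-D))=0$. These automorphisms restrict to the identity on $D$. We obtain a formal scheme $\fY$ over $\Spf R$ with underlying space $\Gamma$, containing the undeformed divisor. It remains to pass from $\Spf R$ to $\Spec R$.

\emph{Step 2: the union of the curves.} Let $\jJ$ be the ideal of $\Gamma$ in $\fY$, and put $B_n=\Spec R/(\eps)^{n+1}$. Consider the moduli problem (3) for $\fY$ over $B_n$. For $n=0$ it is represented by $\sM\times_PB$, whose universal sheaf is killed by some $\jJ^a$. Hence every family over $B_n$ is killed by $\jJ^{a(n+1)}$, and lies on a fixed projective $B_n$-scheme. So the problem is represented by a stack $M_n$ of finite type, which is proper over $B_n$ because $M_0$ is proper over $B$.

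Let $Z_n$ be the disjoint union of the coarse space of the universal curve (for maps) and the Fitting supports of the universal sheaves (for sheaves). These are proper $B_n$-schemes, compatible under base change. They define a proper morphism $q\colon\mathfrak Z\to\fY$ of formal schemes. Let $\kK\subset\jJ$ be the kernel of $\oO_\fY\to q_*\oO_{\mathfrak Z}$, a coherent ideal.

We claim that $\kK+(\eps)$ is an ideal of definition. Apply (F3) over an affine open $\Spf\Lambda\subset\fY$, with $\mathfrak a=(\eps)$. Since $\jJ$ is nilpotent on each $Z_n$, some power of $\jJ$ maps into $(\eps)\Lambda'$. The extension $\Lambda/\kK\subset\Lambda'$ is finite, hence surjective on spectra. So $V(\kK+(\eps))\subset V(\jJ)$ in $\Spec\Lambda$, as claimed.

\emph{Step 3: algebraization.} By the claim, each $V(\kK^j)\subset\fY$ is an $\eps$-adic proper formal scheme over $R$, on which the divisor is ample. By (F3), these formal schemes, their inclusions, their divisors and the maps from these divisors to $D$ come from projective $R$-schemes $\Sigma_1\subset\Sigma_2\subset\cdots$. Put $\yY=\varinjlim\Sigma_j$. It agrees with $\fY$ over every $B_n$.

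Every closed point of $\Sigma_1$ lies on $\Gamma$. There the completed local ring of $\yY$ is that of $\fY$, a power series ring in three variables over a completed local ring of $R$. So the Jacobian condition holds near every closed point, hence everywhere. The bounds on the fibers of $\Sigma_1$ and $\Sigma_1\cap\dD$ follow by semicontinuity. This proves (1). The class $\kappa(\partial/\partial\eps_i)$ reduces modulo $\eps$ to $\pm v_i$, which proves (2).

Finally, the objects in (3) which lie on $\Sigma_j$ form a closed substack of a moduli space for a projective space over $R$. These stacks are proper, and each is closed in the next. By the definition of $\kK$ they all restrict to $M_n$ over $B_n$. Hence they coincide, which proves (3).
\end{proof}

\subsection{Virtual cycles of the deformation}
The fibers of $\yY$ need not have trivial canonical bundle, so we define virtual cycles by the formula in (F1). Embed $\Sigma_2$ in a projective space $\PP_R$ by a power of $\oO(\dD)$. Then $M$ is closed in $A_R=A\times\Spec R$. Here $A$ is the smooth stack of genus zero stable maps to $\PP$, or a projective space containing the moduli space of stable sheaves on $\PP$. Define $\TT$ by (\ref{TT}) with $\yY$ in place of $Y$, and set
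\begin{equation}\label{vir}
\xi=T_A+p^*T_P-\TT,\qquad [M]^{\vir}=\{c(\xi)\cap s(M,A_R)\}_{\dim R-N}.
\end{equation}
Let $z(M)$ be the push-forward of this class to $\Spec R$. It has codimension $N$. For stable maps we compute it on a cover $A'\to A$ as in (F5) and divide by the degree, so that only intersection theory on schemes is needed over $R$. For sheaves put $A'=A$.

\begin{prop}\label{prop:special}
The restriction of $z(M)$ to $B$ is $\deg[\sM]^{\vir}\cdot p^*[\mathrm{pt}]$.
\end{prop}

\begin{proof}
Choose an affine bundle $U\to A'_R$ with $U$ affine. Let $\Spec\Lambda\subset U$ be the preimage of $M$, and let $J$ be its ideal. We freely replace $U$ by an affine \'etale neighborhood of $\Spec\Lambda/(\eps)$. We claim:
\begin{equation}\label{claim}
\text{$J/J^2$ is a quotient of $V^\vee$, for a projective $\Lambda$-module $V$ of class $\xi$.}
\end{equation}

Assume this. Extend $V$ to $U$ by (F4), and lift the surjection to a map $V^\vee\to J$. After shrinking $U$, this presents $\Spec\Lambda$ as the zero scheme of a section of $V$. The pull-back of (\ref{vir}) is the localized top Chern class of this section, and so it commutes with the Gysin map for $\eps=0$ \cite[\S\S6.1, 6.4, 14.1]{Fulton}. By the injectivity in (F2), the class $[M]^{\vir}$ restricts to
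\[
\{c(\xi)\cap s(\sM\times_PB,A\times B)\}_{\dim B-N}
=\{c(-\TT-T_{B/P})\cap c_F(\sM\times_PB)\}_{\dim B-N}.
\]
By (F1) this is the pull-back of $[\sM]^{\vir}$. Pushing forward to $B$ gives the proposition.

We now prove (\ref{claim}). A homomorphism $\lambda\colon J/J^2\to G$ to a finite $\Lambda$-module gives a square-zero extension $U_\lambda$ of $\Spec\Lambda$ by $G$, with a map $U_\lambda\to U$. The composite $U_\lambda\to A_R$ factors through $M$ if and only if $\lambda=0$. We write $\Omega_P$ and $\Omega_A$ also for their pull-backs to $\Lambda$.

\emph{Stable maps.} Since $\Sigma_2\subset\PP_R$, the bundle $T_\yY|_{\Sigma_1}$ is a subbundle of $T_\PP|_{\Sigma_1}$. The quotient $\nN$ is globally generated, so $\pi_*f^*\nN$ is a vector bundle of class $T_A-\TT$. Over $V(J^2)$, compare the universal map to $\PP$ with local extensions of $f$ to maps into $\yY$. Such extensions exist and land in $\Sigma_2$. The differences glue to a section of $f^*\nN\otimes J/J^2$, that is, to a homomorphism $(\pi_*f^*\nN)^\vee\to J/J^2$.

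Let $\lambda$ be the projection to its cokernel $G$. Over $U_\lambda$ the universal map lands in $\yY$, and the difference between $\rho$ and $p$ is a homomorphism $\Omega_P\to G$. After dividing $G$ by its image, $U_\lambda$ maps to $M$. So $\Omega_P\to G$ is surjective, and (\ref{claim}) holds with $V=\pi_*f^*\nN\oplus T_P$.

\emph{Stable sheaves.} The complex $\RHom(F,F)$ is perfect over $\Lambda$, and $\RHom(F,F\otimes G)=\RHom(F,F)\otimes^{\mathbf L}G$. Modulo $\eps$, stability and Serre duality on $Y$ show that it is represented by a complex of finite projective modules
\[
K^0\to K^1\to K^2\to K^3
\]
with $K^0$ and $K^3$ free of rank one. By (F4) we may assume the same over $\Lambda$. Thus $\TT=K^1-K^2$. After shrinking, $\mathrm{id}_F$ generates $K^0$. So the first differential is zero, and $\Hom(F,F\otimes G)=G$.

Let $i\colon\yY_\Lambda\to\yY_U$ be the inclusion, and put $\Phi(G)=\Ext^1(i_*F,i_*(F\otimes G))$. By adjunction, $\Phi(G)$ is computed from the triangle
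\[
F\otimes J/J^2[1]\to\tau_{\geqslant-1}\mathbf{L}i^*i_*F\to F\to F\otimes J/J^2[2].
\]
Put $Q=(K^\bullet)^\vee$. The last arrow corresponds to a morphism $Q\to J/J^2[2]$, which we complete to a triangle $J/J^2[1]\to Q'\to Q\to J/J^2[2]$. Tensor this triangle with $F$, and extend the universal map $F\to F\otimes Q$ to a morphism of triangles. The five lemma gives natural isomorphisms
\[
\Phi(G)\cong\Hom(Q',G[1])=\Hom(\gG,G),\qquad
\gG=\Cok\big(K^{2\vee}\to K^{1\vee}\oplus J/J^2\big).
\]

Take an extension $F'\in\Phi(G)$. The ideal $J$ acts on it through a map $F\otimes J/J^2\to F\otimes G$, which has the form $1\otimes\lambda$. Thus $F'$ is a flat family over $U_\lambda$. The difference between $\rho$ and $p$ on $U_\lambda$ lies in $\Hom(\Omega_P,G)$. If it vanishes, then $F'$ defines a map $U_\lambda\to M\subset A_R$, whose difference from the given map to $A_R$ lies in $\Hom(\Omega_A,G)$. If this also vanishes, then $\lambda=0$ and $F'$ is the constant family, so the extension splits.

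By Yoneda's lemma, the two differences come from homomorphisms $\Omega_P\to\gG$ and $\Omega_A\to\Cok(\Omega_P\to\gG)$, and we have just shown that the second is surjective. By projectivity we obtain a surjection
\[
\Omega_A\oplus\Omega_P\oplus K^{2\vee}\longrightarrow K^{1\vee}\oplus J/J^2.
\]
Let $V^\vee$ be the kernel of its component to $K^{1\vee}$. Then $V$ is projective of class $\xi$, and $V^\vee$ surjects onto $J/J^2$.
\end{proof}

\subsection{The dimension count}
\begin{prop}\label{prop:dim}
Let $\fp\in\Spec R$, let $K$ be an algebraic closure of its residue field, and let $C\subset\yY_K$ be the reduced support of a $K$-point of $M$ over $\fp$. Then $\hgt\fp\geqslant N$. If equality holds, then $C$ is smooth and connected, and either $g(C)>0$ or $N_C\cong\oO_{\PP^1}(-1)^{\oplus2}$.
\end{prop}

\begin{proof}
\emph{Step 1: specialization.} Let $C'\subset\yY_K$ be a projective subscheme of pure dimension one and degree at most $2d$. It is defined over a finite extension of the residue field of $\fp$. Choose a discrete (or trivial) valuation of this field centered at a maximal ideal of $R$, and let $C'_0$ be the flat limit of $C'$. It lies over $\eps=0$. In particular $\det T_\yY$ has degree zero on $C'$.

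The generic lengths of $C'_0$ are at most $2d$, so $I^{2d}\oO_{C'_0}$ has finite support. By Proposition \ref{prop:family}(2) and the right exactness of $H^1$, the classes $\kappa(\partial/\partial\eps_i)$ span $H^1(C'_0,T_Y(-D))$. By Nakayama's lemma over the valuation ring, they span $H^1(C',T_\yY(-\dD))$.

\emph{Step 2: a test curve.} The curve $C$ is connected, being the support of a stable object. We choose a finite map $f\colon Z\to\yY_K$ which is generically an embedding, and whose image has support $C$ and degree at most $2d$. Write $T_Z$ for the sheaf of derivations of $Z$ and $N_f=f^*T_\yY/T_Z$. By Step 1,
\[
\chi(N_f)=3\chi(\oO_Z)-\chi(T_Z).
\]
\begin{enumerate}
\item[(a)] If $C$ is singular, its normalization $\widetilde C$ maps some subscheme of length two to a reduced point. Let $Z$ be obtained from $\widetilde C$ by pinching this subscheme. Then $Z$ has one node or one cusp, and $T_Z$ is the push-forward of $T_{\widetilde C}(-x-y)$ or $T_{\widetilde C}(-x)$, where $x,y$ lie over the singular point. So $\chi(N_f)=-1$ or $-2$.
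\item[(b)] If $C\cong\PP^1$ and $N_C=\oO(a)\oplus\oO(-2-a)$ with $a\geqslant0$, let $Z$ be the double structure on $C$ in the direction $\oO(a)$. Then $\oO_Z$ has graded pieces $\oO,\oO(-a)$, and $T_Z$ has graded pieces $\oO(2),\oO,\oO(2-a)$. So $\chi(N_f)=-1-2a$.
\item[(c)] Otherwise let $Z=C$. Then $\chi(N_f)=0$.
\end{enumerate}
It is enough to prove that $\hgt\fp\geqslant N-\chi(N_f)$.

\emph{Step 3: first order deformations.} Let $\Theta=(T_B\otimes K)\oplus K^r$, viewed as a space of derivations $R\to K$. Its dimension is $\dim R$. Each $\partial\in\Theta$ gives a point of $\Spec R$ with values in $K[\delta]$, where $\delta^2=0$. Let $W$ be the vector space of pairs consisting of $\partial$ and a deformation of $(Z,f)$ over this point, in which $Z$ deforms locally trivially. Local extensions of $f$ differ by sections of $f^*T_\yY$, and local trivializations differ by sections of $T_Z$. So there is an exact sequence
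\[
0\to H^0(N_f)\to W\to\Theta\to H^1(N_f).
\]
The last arrow is the composite of $\kappa\colon\Theta\to H^1(Z,f^*T_\yY(-\dD))$ and the natural map to $H^1(N_f)$. On a curve, a generically surjective map of sheaves is surjective on $H^1$. Hence the natural map is surjective, and by Step 1 so is $\kappa|_{K^r}$. It follows that $\dim W=\dim R+\chi(N_f)$.

Vector fields on $Z$ induce vector fields on $\widetilde C$, so an element of $W$ gives a deformation of $\widetilde C\to\yY_K$. Give each component of $\widetilde C$ its multiplicity in the cycle of our point, and take the corresponding product of the forms (\ref{rho}). The difference between this product and $p$ is a linear map
\[
W\to T_P\otimes K.
\]
This map is surjective. Indeed, any vector in $T_B\otimes K$ can be completed to a $\partial\in\Theta$ with $\kappa(\partial)=0$ on $Z$. Then $f$ extends to the constant family $Z[\delta]$ in such a way that $f^{-1}(\dD)$ and its map to $D$ stay constant. So $\rho$ stays constant, while $p$ moves in an arbitrary direction. The kernel $W_0$ therefore has dimension $\dim R+\chi(N_f)-N$.

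Suppose that $\partial\in\Theta$ kills $\fp$. Then it induces a derivation of $K$. The base change of $(Z,f)$ along $1+\delta\partial\colon K\to K[\delta]$ is a deformation in the direction $\partial$ which still satisfies $\rho=p$. It is locally trivial on $Z$, because $Z$ is \'etale locally defined over $\mathbb{C}$. So $\partial$ lies in the image of $W_0$. Since $R_\fp$ is regular, such $\partial$ form a subspace of codimension at most $\hgt\fp$ in $\Theta$. Thus
\[
\dim R-\hgt\fp\leqslant\dim R+\chi(N_f)-N.\qedhere
\]
\end{proof}

\subsection{Contribution from smooth curves}
\begin{thm}\label{thm:katz}
Let $Y$ be a quasi-projective CY 3-fold such that $\Mb_{0,0}(Y,\beta)$ and all $M_{Y,\beta/k}$ are proper. Then
\[
\GW_{0,\beta}(Y)=\sum_{k|\beta}\frac{1}{k^3}\DT_3(\beta/k).
\]
\end{thm}

\begin{proof}
Write $M^{\GW}$ and $M^{\beta/k}$ for the spaces of Proposition \ref{prop:family}(3). We have $p^*[\mathrm{pt}]\neq0$ by (F2). So by Proposition \ref{prop:special} it is enough to show that
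\begin{equation}\label{cycles}
z(M^{\GW})=\sum_{k|\beta}k^{-3}z(M^{\beta/k}).
\end{equation}
By Proposition \ref{prop:dim}, the image of each $M$ has codimension at least $N$. Hence $z(M)$ is a combination of the components of codimension $N$ of this image. We compare the coefficients at a prime $\fp$ of height $N$.

Make the flat base change $R\to\widehat R_\fp\to R'=K[[x_1,\ldots,x_N]]$. Then $M_{R'}$ is proper over an Artinian quotient of $R'$, hence over $K$, and its normal cone in $A_{R'}$ is its normal cone in $A_K\times\mathbb{A}^N$. Its points have only finitely many cycles, since they lie on the curve $\Sigma_{1,K}$. The cycle is locally constant, because its multiplicities are upper semicontinuous and its degree is fixed. So $M_{R'}$ is a disjoint union of pieces $M_\zeta$ indexed by cycles $\zeta$, and the coefficient of $z(M)$ at $\fp$ is the sum of the numbers
\[
n(M_\zeta)=\deg\{c(-\TT)\cap c_F(M_\zeta)\}_0.
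\]
By Proposition \ref{prop:dim} we have $\zeta=mC$ for a smooth connected curve $C$. There are two cases.

\emph{The case $g(C)>0$.} No genus zero stable map has cycle $\zeta$. For sheaves, take a prime $\ell>m$ and a line bundle $L$ of order $\ell$ on $C$. It comes from a $\mu_\ell$-torsor, so it extends to the formal neighborhood of $C$ in $\yY_{R'}$. Tensoring with $L$ preserves $\chi$, stability and the cycle. It preserves $\rho$, because $L$ is trivial on any finite subscheme. So $\mathbb{Z}/\ell$ acts on $M_\zeta$. The action is free: if $F\otimes L\cong F$, taking the determinant of $F|_C$ modulo torsion gives $L^{a}\cong\oO_C$ for some $1\leqslant a\leqslant m$, which is impossible.

Let $q$ be the quotient map, which is \'etale of degree $\ell$. The complex $\RHom_\pi(F,F)$ is canonically unchanged by tensoring $F$ with a line bundle. Hence it is the pull-back of the invariant summand of its push-forward by $q$. By (F1), the class $c_F(M_\zeta)$ is also a pull-back, with integer coefficients. So the integer $n(M_\zeta)$ is divisible by $\ell$. Since $\ell$ is arbitrarily large, $n(M_\zeta)=0$.

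\emph{The case $C\cong\PP^1$, $N_C\cong\oO(-1)^{\oplus2}$.} The curve $C$ deforms uniquely over every Artinian quotient of $R'$. Let $T\subset\Spf R'$ be the subscheme over which $m$ times this deformation satisfies $\rho=p$. It is Artinian, since $M_{R'}$ lies over an Artinian quotient. Put $e=\deg c_F(T)$.

For a stable map $f$ onto $C$ we have $H^0(f^*N_C)=0$. So every infinitesimal deformation of $f$ factors through the deformation of $C$, and $M^{\GW}_\zeta=\Mb_{0,0}(\PP^1,m)\times T$. On the first factor, $\TT$ is the tangent bundle minus $R^1\pi_*f^*N_C$. Thus $n(M^{\GW}_\zeta)=e/m^3$ by (F6).

Let $F$ be a stable sheaf with support $C$, and let $I_C$ be the ideal of $C$ in $\yY_K$. Suppose that $I_C^jF\neq0=I_C^{j+1}F$ for some $j\geqslant1$. As $I_C^j/I_C^{j+1}$ is a sum of copies of $\oO(j)$, there is a non-zero map $F|_C(j)\to F$. Its image is $G(j)$ for a one-dimensional quotient $G$ of $F$. Then $\chi(G(j))>\chi(G)\geqslant1$, contradicting stability. So $F$ is a stable bundle on $\PP^1$ with $\chi=1$. That is, $F=\oO_C$ and $k=m$. Since $\Ext^1(\oO_C,\oO_C)=0$, we get $M_\zeta=T$ and $n(M_\zeta)=e$.

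In both cases $\zeta$ contributes equally to the two sides of (\ref{cycles}).
\end{proof}

\section{Compact examples}

Let $X=Y\times E$, where $Y$ is a projective CY 3-fold and $E$ is an elliptic curve. We identify $Y$ with a fiber of $X\to E$, and take a non-zero $\beta\in H_2(Y)\subseteq H_2(X)$.

\begin{lem}\label{lem:product}
We have $M_{X,\beta}\cong M_{Y,\beta}\times E$, and $[M_{X,\beta}]^{\vir}=[M_{Y,\beta}]^{\vir}\times[E]$ for a suitable orientation.
\end{lem}

\begin{proof}
A stable sheaf of class $\beta$ has connected support of degree zero over $E$, so it lies over a point of $E$. Let $F$ be a family of such sheaves over $T$. Locally on $T$, the functions on an affine open subset of $E$ act on $F$, and they do so through $\pi_*\mathcal{E}nd(F)=\oO_T$. This gives a morphism $T\to E$ over whose graph $F$ is scheme-theoretically supported. The first assertion follows, and the universal sheaf is $F_Y\boxtimes\oO_{\Delta_E}$.

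Since $\dR\pi_*F_Y$ has rank one, its trace splits off the degree zero part of $\RHom_\pi(F_Y,F_Y)$. By duality the degree three part splits off too. The K\"unneth formula now identifies the obstruction theory of $M_{X,\beta}$ with $\mathbb{V}\oplus\mathbb{V}^\vee[2]$, with the hyperbolic pairing. Here $\mathbb{V}$ is the product perfect obstruction theory of $M_{Y,\beta}\times E$. The Atiyah class of an exterior product is the sum of the two Atiyah classes, so it factors through $\mathbb{V}$.

Hence the cone defining the $\DT_4$ class is the Behrend-Fantechi cone of $\mathbb{V}$, and it lies in a maximal isotropic subbundle. For such a cone and a suitable orientation, the square root Gysin map is the ordinary Gysin map of that subbundle \cite[\S3]{OT1}. This proves the second assertion.
\end{proof}

\begin{thm}\label{thm:product}
For every divisor $H$ on $X$, and the orientations of Lemma \ref{lem:product}, we have
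\[
\GW_{0,\beta}(H\cdot Y)=\sum_{k|\beta}\frac1{k^2}\DT_4(\beta/k\mid H\cdot Y).
\]
\end{thm}

\begin{proof}
The class $\tau(H\cdot Y)$ has degree $H\cdot\beta$ on each curve $\{F\}\times E\subset M_{X,\beta}$. So Lemma \ref{lem:product} gives
\[
\DT_4(\beta/k\mid H\cdot Y)=\frac{H\cdot\beta}{k}\,\DT_3(\beta/k).
\]
A map from a genus zero curve to $E$ is constant and unobstructed. Hence $\Mb_{0,1}(X,\beta)=\Mb_{0,1}(Y,\beta)\times E$, with the product virtual class. The divisor equation gives $\GW_{0,\beta}(H\cdot Y)=(H\cdot\beta)\GW_{0,\beta}(Y)$. Now multiply the identity of Theorem \ref{thm:katz} by $H\cdot\beta$.
\end{proof}

\section{Local surfaces}

Let $S$ be a smooth projective surface, $Y=\Tot_S(K_S)$ and $X=Y\times\mathbb{A}^1$. The group $\mathbb{C}^*$ acts on $X=\Tot_S(\oO_S\oplus K_S)$ with weights $(1,-1)$. The residue invariants of \cite{CMT} are
\begin{align*}
\DT_4^{\rm res}(\beta)&=\pm\int_{[M_{S,\beta}]^{\vir}}c_{\beta^2+1}\big(-\RHom_\pi(F,F)\big),\\
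\GW^{\rm res}_{0,\beta}&=\Res_{t=0}\int_{[\Mb_{0,0}(S,\beta)]^{\vir}}e\big(-\dR\pi_*f^*(\oO_S\otimes t\oplus K_S\otimes t^{-1})\big),
\end{align*}
where the sign is the choice of orientation.

\begin{thm}\label{thm:surface}
If $-K_S$ is nef and $-K_S\cdot\beta>0$, then $M_{X,\beta}^{\mathbb{C}^*}=M_{S,\beta}$, and for suitable orientations
\[
\GW^{\rm res}_{0,\beta}=\sum_{k|\beta}\frac1{k^3}\DT_4^{\rm res}(\beta/k).
\]
\end{thm}

\begin{proof}
Let $F\in M_{Y,\beta}$, and suppose that a map $F\to F\otimes K_S$ has image $G\neq0$. Then $G\otimes K_S^{-1}$ is a subsheaf of $F$ with Euler characteristic $\chi(G)-K_S\cdot[G]\geqslant1$. By stability it is all of $F$. But then $[G]=\beta$ and its Euler characteristic is at least two, a contradiction. So $\Hom(F,F\otimes K_S)=0$.

In particular the tautological section of $K_S$ kills $F$, also in families, and $M_{Y,\beta}=M_{S,\beta}$. As in Lemma \ref{lem:product} we have $M_{X,\beta}=M_{S,\beta}\times\mathbb{A}^1$, with fixed locus $M_{S,\beta}$. By Serre duality $\Ext^2_S(F,F)=0$, so $M_{S,\beta}$ is smooth of dimension $\beta^2+1$. Its obstruction bundle as a moduli space on $Y$ is its cotangent bundle. So $\DT_4^{\rm res}(\beta)$ and $\DT_3(\beta)$ both equal $\pm\chi(M_{S,\beta})$. The same holds for each $\beta/k$.

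For a stable map of class $\beta$ we have $H^0(f^*K_S)=0$. Hence $\Mb_{0,0}(Y,\beta)=\Mb_{0,0}(S,\beta)$, with virtual class $e(R^1\pi_*f^*K_S)\cap[\Mb_{0,0}(S,\beta)]^{\vir}$. The summand $\oO_S\otimes t$ contributes the factor $1/t$, so $\GW^{\rm res}_{0,\beta}=\GW_{0,\beta}(Y)$. All these moduli spaces are proper, and Theorem \ref{thm:katz} applies.
\end{proof}

\section{Local curves}

Let $C$ be a smooth projective curve of genus $g$, and let $L_1,L_2,L_3$ be line bundles of degrees $l_1,l_2,l_3$ with product $\omega_C$. Let $X$ be the total space of $\lL=\bigoplus L_a\otimes t_a$, with zero section $j$. Here the $t_a$ are the characters of the torus $\{t_1t_2t_3=1\}$, and their Chern classes satisfy $\lambda_1+\lambda_2+\lambda_3=0$. The equivariant invariants are defined in \cite{CMT} by
\begin{gather*}
\GW_{0,2[C]}=\int_{\Mb_{0,0}(C,2)}e(-\dR\pi_*f^*\lL),\qquad
\DT_4([C])=\int_{\Pic^g(C)}e(-\dR\Gamma(\lL)),\\
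\DT_4(2[C])=\sum_{i=1}^3\ \sum_{0\leqslant 2m<l_i}\int_{P_{i,m}}
e\Big(\RHom_\pi\big(j_*F_0,\ j_*F_0\oplus j_*F_i\otimes t_i^{-1}\big)^{\rm mov}\Big).
\end{gather*}
The space $P_{i,m}=\Pic^{g+m}(C)\times\mathrm{Sym}^{l_i-1-2m}(C)$ parametrizes inclusions of line bundles $F_0\hookrightarrow F_i\otimes L_i$, through $F_0$ and the divisor of the inclusion.

\begin{thm}\label{thm:curve}
For all $g$ and all $l_a$, we have $\GW_{0,2[C]}=\DT_4(2[C])+\frac18\DT_4([C])$.
\end{thm}

\begin{proof}
For line bundles $F,F'$ on $C$, the Koszul resolution gives
\begin{equation}\label{koszul}
\RHom(j_*F,j_*F')=\sum_b(-1)^b\,\dR\Gamma(F^{-1}\otimes F'\otimes\wedge^b\lL)
\end{equation}
in $K$-theory. So the integrand on $P_{i,m}$ is pulled back from the symmetric product, and the one on $\Pic^g(C)$ from a point. If $g>0$, both $\DT_4$ invariants therefore vanish, and $\Mb_{0,0}(C,2)$ is empty.

Let $g=0$, so that $l_1+l_2+l_3=-2$. Let $e_2,e_3$ be the elementary symmetric functions of the $\lambda_a$, and put
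\[
\Delta=\DT_4([C])=\prod_a\lambda_a^{-l_a-1},\qquad c=[z^2]\prod_a(1-z/\lambda_a)^{-l_a}.
\]

\emph{The GW invariant.} On $\Mb_{0,0}(\PP^1,2)$ the trace gives $f_*\oO=\oO\oplus(\oO(-1)\boxtimes\eta^{-1})$ for a line bundle $\eta$. The branch divisor defines a map of degree $1/2$ to $\PP^2$, under which $\oO(1)$ pulls back to $\eta^2$. So $z=c_1(\eta)$ satisfies $\int z^2=1/8$, and
\[
\GW_{0,2[C]}=\int\prod_a\lambda_a^{-l_a-1}(\lambda_a-z)^{-l_a}=\tfrac18\Delta^2e_3c.
\]

\emph{The $\DT_4$ invariant.} Let $h$ be the hyperplane class of $P_{i,m}=\PP^{l_i-1-2m}$, and put $x=h-\lambda_i$. On $P_{i,m}\times C$ we have $F_0^{-1}\otimes F_i=\oO(1)\boxtimes\oO(-1-2m)$. By (\ref{koszul}), the moving part of the first summand has Euler class $-\Delta^2$. The second summand gives
\[
\phi_m(x)=x^2\prod_a(x+\lambda_a)^{2m-l_a}(x-\lambda_a)^{-2m-2-l_a},
\]
in which the fixed part is the factor $(x+\lambda_i)^{2m-l_i}=h^{-1-\dim P_{i,m}}$. So the integral over $P_{i,m}$ is $-\Delta^2\Res_{x=-\lambda_i}\phi_m\,dx$. This residue vanishes if $2m\geqslant l_i$, so we may sum over all $m\geqslant0$.

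Put $w=x^2+e_2$. Then $\prod_a(x\pm\lambda_a)=xw\pm e_3$ and $x^2-\lambda_a^2=w-e_3/\lambda_a$. Write $\psi(w)=\prod_a(w-e_3/\lambda_a)^{-l_a}$. The sum over $m$ is a geometric series, convergent in Laurent series at each point $x=-\lambda_i$:
\[
\sum_{m\geqslant0}\phi_m\,dx=\frac{x^2\psi(w)\,dx}{(xw-e_3)^2-(xw+e_3)^2}=-\frac{1}{8e_3}\,\psi(w)\frac{dw}{w}.
\]
At $x=-\lambda_i$ the function $w$ is a local coordinate, with value $e_3/\lambda_i$. The only other poles of $\psi\,dw/w$ are $0$ and $\infty$. We have $\psi(0)=e_3/\Delta$, and the constant term of $\psi$ at $\infty$ is $e_3^2c$. The residue theorem gives
\[
\DT_4(2[C])=\frac{\Delta^2}{8e_3}\Big(e_3^2c-\frac{e_3}{\Delta}\Big)=\GW_{0,2[C]}-\tfrac18\DT_4([C]).\qedhere
\]
\end{proof}

\begin{thebibliography}{99}
\bibitem{AM} P.~Aspinwall and D.~Morrison, \emph{Topological field theory and rational curves}, Comm. Math. Phys. 151 (1993).
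\bibitem{Beauville} A.~Beauville, \emph{Counting rational curves on K3 surfaces}, Duke Math. J. 97 (1999).
\bibitem{BF} K.~Behrend and B.~Fantechi, \emph{The intrinsic normal cone}, Invent. Math. 128 (1997).
\bibitem{BJ} D.~Borisov and D.~Joyce, \emph{Virtual fundamental classes for moduli spaces of sheaves on Calabi-Yau four-folds}, Geom. Topol. 21 (2017).
\bibitem{BP} J.~Bryan and R.~Pandharipande, \emph{The local Gromov-Witten theory of curves}, J. Amer. Math. Soc. 21 (2008).
\bibitem{Cao} Y.~Cao, \emph{A proof of GW/$\DT_4$ conjecture on local projective plane}, arXiv:2610.06024.
\bibitem{CL} Y.~Cao and N.~C.~Leung, \emph{Donaldson-Thomas theory for Calabi-Yau 4-folds}, arXiv:1407.7659.
\bibitem{CMT} Y.~Cao, D.~Maulik and Y.~Toda, \emph{Genus zero Gopakumar-Vafa type invariants for Calabi-Yau 4-folds}, Adv. Math. 338 (2018), arXiv:1801.02513.
\bibitem{DIW} A.~Doan, E.-N.~Ionel and T.~Walpuski, \emph{The Gopakumar-Vafa finiteness conjecture}, arXiv:2103.08221.
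\bibitem{Fulton} W.~Fulton, \emph{Intersection theory}, second edition, Springer, 1998.
\bibitem{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique III, premi\`ere partie}, Publ. Math. IH\'ES 11 (1961).
\bibitem{IP} E.-N.~Ionel and T.~Parker, \emph{The Gopakumar-Vafa formula for symplectic manifolds}, Ann. of Math. 187 (2018).
\bibitem{Jou} J.-P.~Jouanolou, \emph{Une suite exacte de Mayer-Vietoris en K-th\'eorie alg\'ebrique}, Lecture Notes in Math. 341, Springer, 1973.
\bibitem{JS} D.~Joyce and Y.~Song, \emph{A theory of generalized Donaldson-Thomas invariants}, Mem. Amer. Math. Soc. 217 (2012).
\bibitem{KT} I.~Karpov and F.~Thimm, \emph{Universal curve counting in Calabi-Yau 4-folds}, arXiv:2611.02717.
\bibitem{Katz} S.~Katz, \emph{Genus zero Gopakumar-Vafa invariants of contractible curves}, J. Differential Geom. 79 (2008).
\bibitem{KP} A.~Klemm and R.~Pandharipande, \emph{Enumerative geometry of Calabi-Yau 4-folds}, Comm. Math. Phys. 281 (2008).
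\bibitem{KV} A.~Kresch and A.~Vistoli, \emph{On coverings of Deligne-Mumford stacks and surjectivity of the Brauer map}, Bull. London Math. Soc. 36 (2004).
\bibitem{Manin} Yu.~Manin, \emph{Generating functions in algebraic geometry and sums over trees}, in: The moduli space of curves, Birkh\"auser, 1995.
\bibitem{OT1} J.~Oh and R.~P.~Thomas, \emph{Counting sheaves on Calabi-Yau 4-folds, I}, Duke Math. J. 172 (2023).
\bibitem{OT2} J.~Oh and R.~P.~Thomas, \emph{Complex Kuranishi structures and counting sheaves on Calabi-Yau 4-folds, II}, arXiv preprint, 2023.
\bibitem{OP} A.~Okounkov and R.~Pandharipande, \emph{The local Donaldson-Thomas theory of curves}, Geom. Topol. 14 (2010).
\bibitem{PP} R.~Pandharipande and A.~Pixton, \emph{Gromov-Witten/Pairs correspondence for the quintic 3-fold}, J. Amer. Math. Soc. 30 (2017).
\bibitem{Pardon} J.~Pardon, \emph{Universally counting curves in Calabi-Yau threefolds}, arXiv:2308.02948.
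\bibitem{Siebert} B.~Siebert, \emph{Virtual fundamental classes, global normal cones and Fulton's canonical classes}, in: Frobenius manifolds, Vieweg, 2004, arXiv:math/0509076.
\bibitem{Stacks} The Stacks Project Authors, \emph{The Stacks Project}.
\bibitem{Thomas} R.~P.~Thomas, \emph{A holomorphic Casson invariant for Calabi-Yau 3-folds, and bundles on K3 fibrations}, J. Differential Geom. 54 (2000).
\bibitem{Toda1} Y.~Toda, \emph{Stability conditions and curve counting invariants on Calabi-Yau 3-folds}, Kyoto J. Math. 52 (2012).
\bibitem{Toda2} Y.~Toda, \emph{Multiple cover formula of generalized DT invariants II: Jacobian localizations}, arXiv:1108.4993.
\end{thebibliography}

\end{document}
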